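\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{On commensurated subgroups of $\SL_2$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}We prove the Margulis--Zimmer conjecture for $\SL_2$ over every global field of positive characteristic.\end{abstract}

\section{Introduction}

Let $\kk$ be a global field of characteristic $p>0$, and $S$ a non-empty set of places of $\kk$, with ring of $S$-integers $\OO_S$. A subgroup of $\SL_2(\kk)$ is \textit{$S$-arithmetic} if it is commensurable with $\SL_2(\OO_S)$. A subgroup $\Lambda$ of a group $\Gamma$ is \textit{commensurated} if $\Lambda\cap\gamma\Lambda\gamma^{-1}$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$.

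If $\Gamma$ is $S$-arithmetic and $S'\subset S$, its $S'$-arithmetic subgroups are commensurated. Margulis and Zimmer asked in the late 1970s whether, for $S$-arithmetic groups of rank at least two, these are the only infinite examples; see \cite{SW}, where the problem is stated over all global fields. We answer it for $\SL_2$ in positive characteristic.

\begin{thm}\label{main}
Suppose that $|S|\ge 2$, and let $\Gamma$ be an $S$-arithmetic subgroup of $\SL_2(\kk)$. Then every infinite commensurated subgroup of $\Gamma$ is $S'$-arithmetic for some non-empty $S'\subset S$.
\end{thm}

For instance, up to commensurability, $\SL_2(\F_q[t,t^{-1}])$ has exactly four commensurated subgroups: $\{1\}$, $\SL_2(\F_q[t])$, $\SL_2(\F_q[t^{-1}])$ and itself.

In characteristic zero, the conjecture was proved by Venkataramana \cite{V} for integral points in $\mathbf{Q}$-rank at least two. Shalom and Willis \cite{SW} proved it for Chevalley groups, and Shalom, Venkataramana and Willis \cite{SVW} for isotropic groups, in both cases when the archimedean rank is at least two. The only result we know in positive characteristic is \cite[Theorem 6]{SVW}, on Chevalley groups of rank at least two with $|S|=1$.

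Neither method applies here. The last result uses the Steinberg commutator relations, which need rank two. The arguments of \cite{SW,SVW} in characteristic zero show that a group of integral unipotent matrices normalizes a subgroup commensurable with $\Lambda$. They rely on its finite generation, which fails in characteristic $p$.

Our starting point is Cornulier's theorem \cite{C} that a length on a simple group over a local field is bounded or proper. His proof reduces to a diagonal element by the Cartan decomposition, and then uses the subgroup which this element contracts. A commensurated subgroup defines a length on $\Gamma$, through a totally disconnected group $H$. The diagonal elements of the local groups do not lie in $H$, but the geodesic flow lets us attach contracted subgroups of $H$ to them. The Ramanujan bound then yields the first half of the theorem.

\begin{prop}\label{unbounded}
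Let $S$ be finite with $|S|\ge2$, and let $\Gamma$ have finite index in $\SL_2(\OO_S)$. A commensurated subgroup of $\Gamma$ which is unbounded at every place of $S$ has finite index.
\end{prop}

The other half concerns subgroups of a tree lattice.

\begin{prop}\label{bounded}
Let $S=\{v,w\}$, and let $\Gamma$ have finite index in $\SL_2(\OO_S)$. An infinite subgroup of $\Gamma\cap\SL_2(\OO_{\{v\}})$ which is commensurated by $\Gamma$ has finite index in $\SL_2(\OO_{\{v\}})$.
\end{prop}

Several ideas are borrowed. Passing to $H$ is the strategy of Margulis and Zimmer, as carried out in \cite{SW}. Proposition \ref{stable} is a version for cocycles of the Baumgartner--Willis formula for the scale \cite{BW}. Deducing concentration from a spectral gap goes back to \cite{GM}. Combining slow growth with Property T follows the scheme of \cite{BFH}. The continuity argument in \S\ref{kernel} is of a kind familiar from \cite{M}, and Lemma \ref{SK} is the Solovay--Kitaev argument, as in \cite{GS}.

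\begin{rem}
The assumption $|S|\ge 2$ is necessary, since $\SL_2(\F_q[t])$ has infinite normal subgroups of infinite index. We do not treat anisotropic groups, nor the other groups of $\kk$-rank one.
\end{rem}

\section{Discussion on lengths}\label{discussion}

Until Section \ref{aux}, $S$ is finite, $|S|\ge2$, and $\Gamma$ has finite index in $\SL_2(\OO_S)$. The letter $C$ denotes constants, which may change from line to line.

Write $G_v=\SL_2(\kk_v)$. Let $K_v$ be its standard maximal compact subgroup, and $K_v(m)$ the principal congruence subgroup of level $m$. The group $K_v$ fixes a vertex $o_v$ of the tree $T_v$, of valency $q_v+1$. Set $G=\prod_{v\in S} G_v$, $K=\prod_{v\in S} K_v$ and
$$|g|=\sum_{v\in S} d(o_v,g_vo_v)\log q_v.$$
Let $a_v\in G_v$ be a diagonal element of translation length $2$. Let $\mu$ be the invariant probability measure on $\Omega=\Gamma\backslash G$, and $\rho$ the representation of $G$ on $L^2(\Omega)$ by right translations. We use the following known facts.

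\begin{enumerate}
\item The group $\Gamma$ is a finitely generated lattice in $G$, and a congruence subgroup \cite{Se1}. It is dense in every proper subproduct of $G$. Its normal subgroups are finite or of finite index \cite{M}, so its abelianization is finite. Its word length is equivalent to $|\cdot|$ \cite{LMR}.

\item (Ramanujan bound) The representation of each $G_v$ on the space $L^2_0(\Omega)$ of functions of mean zero is tempered \cite{D,La}. In particular $a_v$ is ergodic. Moreover, if $\nu_{v,n}$ is the uniform probability measure on $K_va_v^nK_v$ and $R=|a_v^n|$, then
\begin{equation}\label{ram}\|\rho(\nu_{v,n})|_{L^2_0}\|\le C(1+R)e^{-R/2}.\end{equation}

\item (Cusps) Fix $v_0\in S$, and let $\Gamma_0$ be the set of elements of $\Gamma$ lying in $K_w$ for all $w\neq v_0$. Then $\Omega/K=\Gamma_0\backslash G_{v_0}/K_{v_0}$. The graph $\Gamma_0\backslash T_{v_0}$ is a finite graph with finitely many rays attached, along which the order of stabilizers is multiplied by $q_{v_0}$ at each step \cite[II.2]{Se2}.
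\end{enumerate}

Let $r(g)$ be the minimum of $|\gamma^{-1}g|$ over those $\gamma\in\Gamma$ such that $(\gamma^{-1}g)_w\in K_w$ for all $w\ne v_0$. By the third fact, $\mu(gK)$ is comparable to $e^{-r(g)}$, and boundedly many $K$-orbits share a value of $r$. Since neighbouring orbits have comparable measures, we get
\begin{equation}\label{height}\mu\{r>y\}\le Ce^{-y},\qquad r(gh)\le r(g)+C(1+|h|).\end{equation}

For $g\in G_{v_0}$, let $m(g)$ be the least integer greater than $r(g)/\log q_{v_0}$. By the product formula, $\Gamma_0$ permutes the cosets $gK_{v_0}(m(g))$ freely. Choose in each orbit a coset with $|g|=r(g)$, and let $\DD_0$ be the union of these. Then $\DD=\DD_0\times\prod_{w\ne v_0}K_w$ is a fundamental domain for $\Gamma$. Define $[g]\in\Gamma$ by $g\in[g]\DD$. Then:
\begin{itemize}
\item $[\gamma g]=\gamma[g]$ for $\gamma\in\Gamma$;
\item $[gk]=[g]$ if $k\in K_w$ with $w\neq v_0$, or if $k\in K_{v_0}(m)$ with $m\ge C(1+r(g))$;
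\item the word length of $[g]^{-1}[g']$ is at most $C(1+r(g)+r(g')+|g^{-1}g'|)$.
\end{itemize}
In particular $\Gamma$ is a square-integrable lattice.

A \textit{completion} of $\Gamma$ is a homomorphism, with dense image, to a second countable totally disconnected locally compact group $H$. We omit it from the notation. Such an $H$ is compactly generated, and it is unimodular because $\Gamma$ has finite abelianization. If $V\subset H$ is a compact open subgroup, its preimage $\Gamma\cap V$ is commensurated. Every commensurated subgroup $\Lambda$ arises in this way, from the closure of $\Gamma$ in the permutation group of $\Gamma/\Lambda$. If $\Lambda$ is infinite, it is Zariski dense, since $\Gamma$ normalizes the identity component of its Zariski closure.

For subgroups $A,B$ of $H$, with $A$ compact and $B$ open, put
$$(A|B)=\log[A:A\cap B].$$
This is non-decreasing in $A$, and $(A|B\cap B')=(A|B)+(A\cap B|B')$. On compact open subgroups it satisfies the triangle inequality. Thus
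$$\ell(h)=(V|hVh^{-1})$$
is a \textit{length} on $H$: it is symmetric, subadditive and locally bounded. A length is \textit{sublinear} if it is negligible with respect to the word length.

To transfer $\ell$ to $G$, set
$$V_g=[g]V[g]^{-1},\qquad c(g,g')=\max_{k,k'\in K}(V_{gk}|V_{g'k'}).$$
The function $c$ is symmetric and $\Gamma$-invariant, and satisfies the triangle inequality. It exceeds $(V_g|V_{g'})$ by at most $C(1+r(g)+r(g'))$, and $g\mapsto c(g,gh)$ is in $L^2(\Omega)$, locally uniformly in $h$. By Kingman's theorem, there is a constant $\alpha_v\ge0$, the \textit{drift} at $v$, such that
\begin{equation}\label{drift}c(g,ga_v^n)/|a_v^n|\longrightarrow\alpha_v.\end{equation}
The convergence holds in $L^2$, since these functions are dominated by Birkhoff averages of an $L^2$ function.

\section{Elementary results}

A locally compact group is \textit{locally elliptic} if each compact subset lies in a compact subgroup. This property passes to closed subgroups and to extensions. Every locally compact group has a largest closed normal locally elliptic subgroup, its \textit{radical}, and the quotient has trivial radical (Platonov; see \cite[4.D]{CH}).

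\begin{lem}\label{gen}
Let $Q$ be a totally disconnected locally compact group, $V$ a compact open subgroup, and $\Delta$ a dense subgroup.
\begin{itemize}
\item[(i)] If $E=VEV$ is compact, there is a finite $\Sigma\subset\Delta$ with $E^n=\Sigma^nV$ for all $n\ge1$.
\item[(ii)] If $\Delta$ is an increasing union of compact subgroups, then $Q$ is locally elliptic.
\end{itemize}
\end{lem}
\begin{proof}
Write $E=\Sigma V$ with $\Sigma\subset\Delta$ finite. Then $V\Sigma\subset\Sigma V$, whence (i). In (ii), the subgroup generated by a symmetric $E$ lies in $\langle\Sigma\rangle V$, which has compact closure.
\end{proof}

If $N$ is a closed subgroup of $H$, and $A,B$ are compact open subgroups, set
$$m_N(A,B)=(N\cap A|B)-(N\cap B|A).$$
This is the logarithm of the ratio of the Haar measures of $N\cap A$ and $N\cap B$ in $N$. Hence
$$m_N(A,B)+m_N(B,B')=m_N(A,B'),\qquad |m_N(A,B)|\le\max\big((A|B),(B|A)\big).$$
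The number $m_N(A,B)$ only depends on which cosets of $A\cap B$, in $A$ and in $B$, meet $N$. So it passes to the limit along decreasing intersections, and along closures of increasing unions, of subgroups $N$.

\begin{lem}\label{equi}
Let $F\in L^2(\Omega)$ be invariant under an open subgroup $K'=\prod K'_v$ of $K$. Then, for all $z\in G$,
$$\Big|\rho(\nu_{w,n})F(z)-\int F\Big|\le Ce^{-|a_w^n|/3}e^{r(z)/2}[K:K']^{1/2}\|F\|_2.$$
\end{lem}
\begin{proof}
The function $\rho(\nu_{w,n})F$ is constant on $zK'$, which has measure at least $\mu(zK)/[K:K']$. Apply (\ref{ram}).
\end{proof}

\section{Lengths along the geodesic flow}

In this section, $H$ is any completion of $\Gamma$, $V$ is a compact open subgroup, and $\Lambda=\Gamma\cap V$.

\subsection{Contracted subgroups}

Fix $v\in S$ and write $a=a_v$. Let $P_v\subset G_v$ be the stabilizer of the end $\lim a^no_v$, and $P=P_v\times\prod_{w\ne v}G_w$. The space of closed subgroups of $H$ carries the Chabauty topology.

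\begin{prop}\label{stable}
There is a Borel map $N$ from $G$ to the closed subgroups of $H$, with locally elliptic values, such that:
\begin{itemize}
\item[(i)] $N(\gamma g)=\gamma N(g)\gamma^{-1}$ for $\gamma\in\Gamma$;
\item[(ii)] for each $h\in P$, we have $N(gh)=N(g)$ for almost all $g$;
\item[(iii)] $\int_\Omega m_{N(g)}(V_{ga},V_g)\,d\mu=\alpha_v|a|$.
\end{itemize}
\end{prop}
\begin{proof}
Let $Z_0\ni a$ be a countable dense subgroup of the centralizer of $a$ in $G$. For $E\subset Z_0$ finite and non-empty, put
$$W_n=\bigcap_{z\in E}V_{ga^nz},\qquad Q_k=\bigcap_{n\ge k}W_n,\qquad Q^E(g)=\overline{\bigcup_kQ_k}.$$
Define $N(g)=\bigcap_EQ^E(g)$. It is obtained by monotone limits, so it is Borel in $g$. It is locally elliptic by Lemma \ref{gen}, and (i) is clear.

For $z\in Z_0$ we have $Q^E(gz)=Q^{zE}(g)$, so $N(gz)=N(g)$. Let $u\in P_v$ be unipotent and $z\in E$. Then $z^{-1}a^{-n}ua^nz\in K_v(n)$ for large $n$. On the other hand, $r(ga^nz)=O(\log n)$ almost surely, by (\ref{height}). Therefore $[gua^nz]=[ga^nz]$ for large $n$, and $N(gu)=N(g)$. The elements $h$ satisfying (ii) form a closed subgroup, because translation is continuous in measure. This proves (ii).

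By dominated convergence, it suffices to prove (iii) with $Q=Q^E$ in place of $N$. Since $Q(ga)=Q(g)$ and $m_Q(V_g,W_0)$ is integrable, we can also replace $(V_{ga},V_g)$ by $(W_1,W_0)$. Set $\phi(k)=\int(Q_k|W_0)$. As $Q_k$ is compact and $a$ preserves $\mu$,
$$\int m_{Q_k}(W_1,W_0)=\int(Q_k|W_0)-\int(Q_k|W_1)=\phi(k)-\phi(k-1).$$
Letting $k\to\infty$, we get $\int m_Q(W_1,W_0)=\lim\phi(k)/k$.

Now let $Y=W_0\cap\dots\cap W_{k-1}$. From $(Q_k\cap W_0|Y)\le(W_k\cap W_0|Y)$, we deduce
$$0\le(W_k|W_0)-(Q_k|W_0)\le(W_k|Y)-(Q_k|Y).$$
The numbers $e_j=\int(W_1\cap\dots\cap W_j|W_0)$ decrease to $e_\infty=\int(Q_1|W_0)$. Expanding $Y$ one factor at a time, we see that the right-hand side has integral $\sum_{j=1}^k(e_j-e_\infty)=o(k)$. Hence $\lim\phi(k)/k=\lim\frac1k\int(W_k|W_0)=\alpha_v|a|$.
\end{proof}

\subsection{Positive drift}

\begin{prop}\label{positive}
Suppose that $\Lambda$ is infinite and that $\alpha_v=\max_{w\in S}\alpha_w>0$. Then $\Lambda$ is bounded in $G_v$.
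\end{prop}
\begin{proof}
Fix $w\ne v$. We construct a function on the boundary of $T_v$, and estimate its upper tail in two ways.

\medskip\noindent\textit{The function.} For $h\in P$, set $b(g,h)=m_{N(g)}(V_{gh},V_g)$ and $\chi(h)=\int b(\cdot,h)$. Then $b(g,hh')=b(g,h)+b(gh,h')$. So $\chi:P\to\R$ is a measurable homomorphism. It vanishes on the factors other than $P_v$, on unipotent elements and on compact subgroups, and $\chi(a)=\alpha_v|a|$.

The cocycle $b-\chi$ defines an affine isometric action of $P$ on $L^2_0(\Omega)$. By (\ref{ram}), its average over $\nu_{w,n}$ is a strict contraction for large $n$. The fixed point of this contraction is fixed by the factors of $P$ other than $G_w$, and in particular by $a$. By ergodicity, $a$ has no other fixed point, so $G_w$ fixes it too. Thus there is $f\in L^2(\Omega)$ such that, for each $h\in P$,
\begin{equation}\label{cob}b(g,h)=\chi(h)+f(gh)-f(g)\quad\text{almost everywhere.}\end{equation}

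The function $F(g)=m_{N(g)}(V,V_g)+f(g)$ on $G$ satisfies $F(gh)=F(g)-\chi(h)$ for $h\in P$. It also satisfies $F(\lambda g)=F(g)$ for $\lambda\in\Lambda$, because $\lambda$ normalizes $V$. Identify $G/P$ with $\partial T_v$, and let $\sigma$ be its $K$-invariant probability measure. After modifying $F$ on a null set, we can define $\Phi(kP)=F(k)$ for $k\in K$. The two invariance properties give
\begin{equation}\label{bus}\Phi(\lambda x)=\Phi(x)+\alpha_v|\lambda_v|\end{equation}
for almost every $x$ such that $\lambda x$ lies in the shadow of $\lambda o_v$, seen from $o_v$. Also $\Phi(kP)-f(k)$ is bounded on $K$.

\medskip\noindent\textit{Upper bound.} Fix $\varepsilon>0$, and $s_0$ such that $\mu\{f>s_0\}\le1/10$. Let $B\subset\Omega$ be the image of $\{k\in K:f(k)\ge s\}$, and suppose that $\mu(B)>0$. Choose $n$ so that $R=|a_w^n|$ is the least possible value above $(1+\varepsilon)\log(1/\mu(B))+C_\varepsilon$, where $C_\varepsilon$ is a large constant.

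Pick $\Gamma k\in B$ uniformly, and $h$ independently with law $\nu_{w,n}$. By (\ref{ram}), the probability that $f(kh)>s_0$ is at most
$$1/10+C(1+R)e^{-R/2}\mu(B)^{-1/2}\le1/5.$$
Next, $c(k,kh)=c(1,k_wh)$ has the law of $c(k',k'a_w^n)$, with $k'$ uniform in $K$. By (\ref{drift}), it is at most $(\alpha_w+\varepsilon)R$ with probability at least $1/2$. So (\ref{cob}) gives $s\le s_0+(\alpha_w+\varepsilon)R$. Since $\alpha_w\le\alpha_v$, we conclude that, for every $\varepsilon>0$,
\begin{equation}\label{tail}\sigma\{\Phi\ge\alpha_vs\}=O(e^{-(1-\varepsilon)s})\qquad(s\to\infty).\end{equation}

\medskip\noindent\textit{Lower bound.} Choose $s_1$ with $\sigma\{\Phi<-s_1\}\le1/3$. Let $\lambda\in\Lambda$ with $|\lambda_v|=s>0$. The shadow of $\lambda o_v$ has measure comparable to $e^{-s}$. Its preimage under $\lambda$ has measure $q_v/(q_v+1)\ge2/3$, and $\lambda$ multiplies $\sigma$ by a constant on this preimage. By (\ref{bus}), we have $\Phi\ge\alpha_vs-s_1$ on at least half of the shadow.

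Distinct vertices of a sphere have disjoint shadows. So (\ref{tail}) shows that the orbit $\Lambda o_v$ has subexponential growth. Being Zariski dense, $\Lambda$ preserves no end and no pair of ends of $T_v$. If it were unbounded, it would contain a Schottky subgroup, and its orbit would grow exponentially.
\end{proof}

\subsection{Zero drift}

\begin{prop}\label{zero}
If all the drifts vanish, then $\ell$ is sublinear on $H$.
\end{prop}
\begin{proof}
Let $D(h)$ be the $L^2$ norm of $g\mapsto c(g,gh)$. This is a length on $G$. By (\ref{drift}) and the Cartan decomposition, $D(h)=o(|h|)$. We have to pass from this mean estimate to individual elements, whose geodesics may go deep into the cusps.

Let $\gamma\in\Gamma$ and $n=|\gamma|$. Fix distinct places $v,w$, and write $\gamma=yy'$, with $y\in G_v$ and $y'$ in the product of the other factors. Let $h,h'$ be independent, with laws $\nu_{v,j}$ and $\nu_{w,j}$, where $j=\lceil C_0n\rceil$ and $C_0$ is a large constant. Then
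\begin{align*}
c(1,\gamma)\le{}&c(1,h')+c(h',h'y)+c(yh',yh'h)\\
&+c(yh,yhh')+c(yh,yhy')+c(\gamma,\gamma h).
\end{align*}
The first and last terms have expectation $o(n)$, as $K$ has positive measure in $\Omega$.

The expectation of each other term has the form $\rho(\nu)F(z)$. Here $\nu$ is the law of $h$ or $h'$, $z\in\{1,y\}$, and $F(g)$ is one of
$$c(g,gy),\qquad\mathbf{E}\,c(g,gh),\qquad\mathbf{E}\,c(g,gh'),\qquad c(g,gy').$$
Each $F$ has $L^2$ norm $o(n)$, and is invariant under a subgroup of index at most $Ce^n$ in $K$. Moreover $r(z)\le C(1+n)$. For $C_0$ large, Lemma \ref{equi} bounds these expectations by $2\|F\|_2$.

Thus $\ell$ is sublinear on $\Gamma$. As it is bi-invariant under $V$, it is sublinear on $H$ by Lemma \ref{gen}(i).
\end{proof}

We need two theorems of Shalom \cite[Theorems 6.1 and 4.1, and \S2]{Sh}. First, a compactly generated, second countable group without Property T has a unitary representation with non-zero reduced first cohomology. Second, consider a square-integrable irreducible lattice in a product, and a cocycle with values in a unitary representation of this lattice. Up to a limit of coboundaries, the cocycle is a sum of cocycles, each with values in a subrepresentation on which the lattice acts through a continuous representation of one factor.

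\begin{lem}\label{T}
If $\Lambda$ is unbounded in every $G_v$, then $H$ has Property T.
\end{lem}
\begin{proof}
Consider a continuous affine isometric action of $H$ on a Hilbert space. We show that it almost has fixed points.

Take a closed subspace on which the linear action of $\Gamma$ extends continuously to some $G_v$. It is $H$-invariant, and the vectors with open stabilizer in $H$ are dense in it. Such a vector is fixed by a finite index subgroup of $\Lambda$, hence by $G_v$, by the Howe--Moore theorem. So $\Gamma$ acts trivially on the subspace, and every cocycle with values in it is zero. By Shalom's second theorem, there are points $x_i$ with $\|\gamma x_i-x_i\|\to0$ for all $\gamma\in\Gamma$.

For a compact open subgroup $A$, let $p_A$ be the $1$-Lipschitz map given by averaging over $A$. If $A'\subset A$ is an open subgroup, then $p_Ax$ is an average of finitely many points $p_{A'}\gamma x$ with $\gamma\in\Gamma$. So $\|p_Ax_i-p_{A'}x_i\|\to0$. Since $\gamma p_V=p_{\gamma V\gamma^{-1}}\gamma$, it follows that $\|\gamma p_Vx_i-p_Vx_i\|\to0$ for all $\gamma\in\Gamma$. The points $p_Vx_i$ are fixed by $V$, and $H=\Gamma V$. So they are almost fixed, uniformly on compact subsets of $H$.
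\end{proof}

\begin{proof}[Proof of Proposition \ref{unbounded}]
Write the subgroup as $\Lambda=\Gamma\cap V$. By Proposition \ref{positive}, all the drifts vanish. So $\ell$ is sublinear, and $H$ has Property T.

Let $H$ act on $L^2(H)$ by conjugation. The normalized indicator function of $V$ has coefficient $e^{-\ell}$. If there were no non-zero invariant vector, some compactly supported probability measure $\nu$ would act with norm less than $1$. Then $\int e^{-\ell}d\nu^{*n}$ would decay exponentially, contradicting sublinearity.

So there is an invariant vector $f\neq0$. The function $h\mapsto\int|f(hx)f(x)|\,dx$ is continuous, invariant under conjugation, positive at $1$, and vanishes at infinity. Hence $H$ has a compact neighbourhood of $1$ which is invariant under conjugation, and $\ell$ is bounded. A subgroup whose intersections with its conjugates have bounded index is commensurable with a normal subgroup \cite{BL}. As $\Lambda$ is infinite, it has finite index.
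\end{proof}

\section{Subgroups of a tree lattice}

We now prove Proposition \ref{bounded}. Let $\Lambda$ be the given subgroup, and take $v_0=v$, so that $\Lambda\subset\Gamma_0$. Let $H$ be the closure of $\Gamma$ in the product of $G_w$ and of the completion attached to $\Lambda$. The closure of $\Lambda$ is a compact open subgroup of $H$. Let $\pi:H\to G_w$ be the projection, and $J$ its kernel. We have to show that the open subgroup $L=\pi^{-1}(K_w)$, which contains $\Gamma_0$, is compact.

\subsection{The projection is open}

This can be deduced from \cite{P}, but contraction gives a direct proof. Choose $t=\mathrm{diag}(\epsilon,\epsilon^{-1})\in\Gamma$ with $|\epsilon|_w<1$. By \cite[Lemma 1]{W}, $H$ has a compact open subgroup $V=V_-V_+$, where $V_\pm=\bigcap_{n\ge0}t^{\pm n}Vt^{\mp n}$.

The group $\pi(V_+)$ is lower triangular, so it fixes $0$ in the projective line. The group $\pi(V_-)$ is upper triangular and is mapped into itself by conjugation by $t$, so it contains the diagonal parts of its elements. Therefore the orbit $I=\pi(V)\cdot0$ is a compact additive subgroup of $\kk_w$, with $\epsilon^2I\subset I$, and $\pi(V)$ contains the translations by $I$. By Zariski density, $I\neq0$. The union $I'=\bigcup_n\epsilon^{-2n}I$ is a vector subspace of $\kk_w$ over $\F_p((\epsilon^2))$, so it is closed.

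For $y$ in some non-zero ideal of $\OO_S$, the map $x\mapsto x/(1+xy)$ comes from an element of $\Gamma$. It fixes $0$ and commensurates $\pi(V)$, so it maps a neighbourhood of $0$ in $I$ into $I$. Take $x\in I\smallsetminus\{0\}$, and subtract from $\epsilon^{2n}x$ its image. We get $x^2y/(1+\epsilon^{2n}xy)\in I'$ for large $n$, hence $x^2y\in I'$. The ideal is dense in $\kk_w$, so $I'=\kk_w$, and $I$ is open by Baire's theorem.

By symmetry, $\pi(V)$ contains open subgroups of both unipotent groups, so it is open. As $\Gamma$ is dense in $G_w$, the map $\pi$ is also surjective.

\subsection{The kernel is locally elliptic}\label{kernel}

In this paragraph we replace $H$ by its quotient by the radical of $J$. So $J$ has trivial radical, and we prove that $J=1$.

Apply Proposition \ref{stable} at the place $w$. By (ii), we can view $N$ as a map on $G_w$. Given $j\in J$, choose $\gamma_i\in\Gamma$ tending to $j$, so that $\gamma_i\to1$ in $G_w$. Then $N(\gamma_ig)$ tends to $N(g)$ locally in measure. But it equals $\gamma_iN(g)\gamma_i^{-1}$, which tends to $jN(g)j^{-1}$. Letting $j$ range over a countable dense subset, we see that $J$ normalizes $N(g)$ for almost all $g$. The subgroup $N(g)\cap J$ is then normal in $J$ and locally elliptic, hence trivial. So $N(g)$ lies in the centralizer $Z$ of $J$, and embeds in $G_w$.

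We have $\alpha_w>0$, because $(V_g|V_{g'})\ge(\pi(V_g)|\pi(V_{g'}))$ and $\pi$ is open. If $N(g)$ had order at most $2$ almost everywhere, the integrand in Proposition \ref{stable}(iii) would be the coboundary of a bounded function, and its integral would vanish. So the normal subgroup $\pi(Z)$ is not central. Thus $\pi(Z)=G_w$ and $H=JZ$.

Consider the completion $H/Z$. The preimage in $\Gamma$ of a compact open subgroup is dense in $G_w$. It contains a finite index subgroup of $\Lambda$, so it is unbounded in $G_v$ as well. By Proposition \ref{unbounded}, $H/Z$ is compact.

Hence the centre $J\cap Z$ of $J$ is cocompact in $J$. A compact open subgroup of $J$ therefore has finitely many conjugates in $J$. Their intersection is trivial, so $J$ is discrete. By Schur's theorem, $[J,J]$ is finite, hence trivial. So $J$ is abelian, torsion-free, and central in $H$.

The group $H$ is the amalgam of the stabilizers of two adjacent vertices of $T_w$, over the stabilizer of the edge. In each of these three groups, $J$ is central and cocompact. By transfer, a homomorphism $J\to\R$ has a unique continuous extension to each of them, and so it extends to $H$. Since $\Gamma$ has finite abelianization, it is zero. Hence $J=1$.

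\subsection{The kernel is compact}

We return to the original $H$. We now know that $L$ is locally elliptic. This does not suffice, because $\Gamma_0$ is not finitely generated. We shall move generators of $L$ out of the cusps along a random geodesic of $T_w$, and then bring them back.

Choose a compact open subgroup $V\subset L$ with $\pi(V)=K_w$. As in Lemma \ref{gen}, choose a finite symmetric generating set $\Sigma\ni1$ of $\Gamma$ such that $E=\Sigma V$ is symmetric and bi-invariant under $V$. Let $L_x$ be the compact subgroup generated by
$$L\cap E^x=(\Gamma_0\cap\Sigma^x)V.$$
Then $L=\bigcup_xL_x$. For $A\subset L$, write $A(m)=A\cap\pi^{-1}(K_w(m))$. Put $a=a_w$.

A \textit{path for} $\tau\in\Gamma_0$ is a sequence $1=\xi_0,\dots,\xi_l=\tau_v$ in $G_v$ with $|\xi_i^{-1}\xi_{i+1}|\le|a_v|$. Its \textit{height} is $\max_ir(\xi_i)$. A word of length $l$ in a fixed finite subset of $\Gamma_0$ has a path of length $O(l)$ and bounded height.

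\begin{lem}\label{low}
Let $\tau\in\Gamma_0(2j)$ have a path $(\xi_i)$, and let $g\in\DD$ and $y\ge1$. If $r(g)\le y$ and $r(\xi_ig_wa^j)\le y$ for all $i$, then $[ga^j]^{-1}\tau[ga^j]\in L_{Cy}$.
\end{lem}
\begin{proof}
Extend the path by geodesics, so that it goes from $g_v$ to $\tau_vg_v$. By (\ref{height}), we have $r(\xi g_wa^j)\le Cy$ along the extended path. The quotient of two consecutive elements $[\xi g_wa^j]$ therefore lies in $\Gamma_0\cap\Sigma^{Cy}$. The first of these elements is $[ga^j]$. The last is $[\tau ga^j]=\tau[ga^j]$, because $\tau_w$ fixes the vertex $g_wa^jo_w$.
\end{proof}

If $g$ is uniform in $\DD$, then $g_w$ is uniform in $K_w$. For fixed $\xi\in G_v$, the probability that $r(\xi g_wa^j)>y$ is the value at $\xi$ of the $K$-invariant function $\rho(\nu_{w,j})1_{\{r>y\}}$. By (\ref{height}) and Lemma \ref{equi}, it is bounded by each of
\begin{equation}\label{two}Ce^{r(\xi)-y}\qquad\text{and}\qquad Ce^{-y}+Ce^{r(\xi)/2-|a^j|/3}.\end{equation}

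For a large integer $n$, set $x=\lceil\sqrt n\rceil$, $M=n^2$ and $\gamma_i=[ga^i]$.

\begin{lem}\label{transport}
With probability tending to $1$ as $n\to\infty$, for $g$ uniform in $\DD$, we have
$$\gamma_0L_x(M)\gamma_0^{-1}\subset\gamma_nL_{Cx}\gamma_n^{-1}.$$
The same holds with $a^{-1}$ in place of $a$.
\end{lem}
\begin{proof}
We first choose some test elements, using Lemma \ref{SK} below.

Let $V'=\bigcap_{s\in\Sigma}sVs^{-1}$, and fix $m_0$ with $K_w(m_0)\subset\pi(V')$. Take a representative in $\Gamma$ for each coset of $V'$ in $V$ which meets $V(m_0)$. Multiply it on the right by a word of length at most $n^C$ in a fixed finite subset of $\Gamma\cap V'$, so as to obtain an element of $\Gamma_0(M)$. This gives a set $\Theta$ of bounded cardinality. There is a constant $c_0$ such that
\begin{equation}\label{step}V(m)\subset\Theta\cdot sV(m-c_0)s^{-1}\qquad(s\in\Sigma,\ m_0+c_0\le m\le M).\end{equation}
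The \textit{tests of the first kind} are the elements $s\theta s^{-1}$, with $s\in\Sigma^x$ and $\theta\in\Theta$.

Next, multiply each $\gamma\in\Gamma_0\cap\Sigma^x$ on the right by a word of length at most $n^C$ in a fixed finite subset of $\Gamma\cap V$, so as to obtain an element of $\Gamma_0(M)$. These are the \textit{tests of the second kind}. Together with $V(M)$, they generate $L_x(M)$. Indeed, the set $E'=(L\cap E^x)(M)$ is normalized by $V$, and $L\cap E^x=E'V$. So $E'$ generates $L_x(M)$, and each element of $E'$ lies in $\tau V(M)$ for a test $\tau$ of the second kind.

There are at most $e^{Cx}$ tests. Each lies in $\Gamma_0(2n)$, and has a path of length at most $n^C$ and height at most $Cx$, by (\ref{height}). Apply Lemma \ref{low} to $\gamma_i^{-1}ga^i$, which is uniform in $\DD$, with $j=n-i$ and with $y$ a large multiple of $x$. By the first bound in (\ref{two}) and a union bound, with probability tending to $1$,
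$$\gamma_i\tau\gamma_i^{-1}\in A:=\gamma_nL_{Cx}\gamma_n^{-1}\qquad\text{for all tests $\tau$ and all $0\le i\le n$.}$$
By (\ref{height}), we can also assume that $\gamma_i^{-1}\gamma_{i+1}\in\Sigma^x$ for all $i<n$.

Now apply (\ref{step}) letter by letter along the resulting word from $\gamma_0$ to $\gamma_n$. It has at most $nx$ letters, and $M-c_0nx\ge m_0$. We find that each element of $\gamma_0V(M)\gamma_0^{-1}$ is a product of elements $\gamma_i\tau\gamma_i^{-1}$, with $\tau$ of the first kind, and of an element of $\gamma_nV\gamma_n^{-1}$. So it lies in $A$. The tests of the second kind, with $i=0$, complete the proof.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{bounded}]
Let $h$ be a large integer, and $\gamma\in\Gamma_0\cap\Sigma^h$. Take $n=C_1h$, where $C_1$ is a large constant. By Lemma \ref{SK}, there is $\tau\in\gamma V\cap\Gamma_0(2M)$ with a path of length at most $n^C$ and height at most $Ch$.

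Apply Lemma \ref{low} with $j=n$, and with $y$ a small multiple of $x$. By the second bound in (\ref{two}), we have $\gamma_n^{-1}\tau\gamma_n\in L_x$ with probability tending to $1$, uniformly in $\gamma$. This element lies in $L(2M-2n)$, hence in $L_x(M)$.

The point $ga^n$ is uniformly distributed in $\Omega$, so we can apply Lemma \ref{transport} to it, with $a^{-1}$. As $\gamma_0=1$, this gives $\gamma_nL_x(M)\gamma_n^{-1}\subset L_{Cx}$ with probability tending to $1$. For large $h$, both events occur for some $g$. So $\tau$, and hence $\gamma$, belongs to $L_{Cx}$.

Since $Cx=O(\sqrt h)$, we get $L_h=L_{h-1}$ for all large $h$. Thus $L$ is compact.
\end{proof}

\section{Auxiliary results}\label{aux}

\begin{lem}\label{SK}
Let $\Delta$ be a subgroup of $K_w$ with open closure. There is a finite subset of $\Delta$ such that, for all $m\ge2$, each element of $\overline\Delta$ is congruent modulo $K_w(m)$ to a word of length at most $m^C$ in this subset.
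\end{lem}
\begin{proof}
Choose $m_1\ge12$ with $K_w(m_1)\subset\overline\Delta$, and a finite symmetric subset of $\Delta$ which represents $\overline\Delta$ modulo $K_w(3m_1)$. Let $F(m)$ be the word length needed modulo $K_w(m)$, and let $\varpi$ be a uniformizer.

Modulo $K_w(4m)$, each element of $K_w(3m)$ is a product of three commutators of elements of $K_w(m)$. The two unipotent parts are commutators of unipotent matrices with $\mathrm{diag}(1+\varpi^m,(1+\varpi^m)^{-1})$, because $(1+\varpi^m)^2-1$ has valuation $m$ or $2m$. The diagonal part comes from an upper and a lower unipotent matrix, of levels $m$ and $2m$.

Modulo $K_w(4m)$, these commutators only depend on their arguments modulo $K_w(3m)$. Hence $F(4m)\le13F(3m)$ for $m\ge m_1$, and $F$ grows polynomially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We can suppose that $\Gamma\subset\SL_2(\OO_S)$. Let $\Lambda$ be an infinite commensurated subgroup.

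First let $S$ be finite, and let $S'$ be the set of places at which $\Lambda$ is unbounded. It is non-empty because $\Gamma$ is discrete in $G$. Passing to a finite index subgroup, we can suppose that $\Lambda\subset\SL_2(\OO_{S'})$. If $|S'|\ge2$, apply Proposition \ref{unbounded} to $\Gamma\cap\SL_2(\OO_{S'})$. If $S'=\{v\}$, apply Proposition \ref{bounded} to $\Gamma\cap\SL_2(\OO_{\{v,w\}})$, for any other $w\in S$.

Now let $S$ be infinite. The traces of torsion elements of $\SL_2(\kk)$ form a finite set, so the Zariski dense subgroup $\Lambda$ has an element of infinite order. By the finite case, $\Lambda$ contains a finite index subgroup $\Delta$ of $\SL_2(\OO_{\{v\}})$ for some $v\in S$. Let $O$ be the closure of $\Lambda$ in the restricted product of the groups $G_w$, over all places $w\ne v$. By strong approximation, $\overline\Delta$ is compact and open. So $O=\Lambda\overline\Delta$ is open, and $\Lambda$ has finite index in $\SL_2(\kk)\cap O$.

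Put $O_w=O\cap G_w$. It is compact if $w\notin S$. If $w\in S$, it is commensurated by $G_w$, which lies in the closure of $\Gamma$. So $G_w$ acts on a connected locally finite graph with vertex set $G_w/O_w$. By Cornulier's theorem \cite[Theorem 1.4]{C}, this action is bounded or proper; that is, $O_w$ is equal to $G_w$ or is compact. When $O_w$ is compact, the unbounded length $g\mapsto(O_w|gO_wg^{-1})$ is proper by the same theorem, so the normalizer of $O_w$ is compact. For all but finitely many such $w$, both groups equal the maximal compact subgroup $K_w$.

The group $O$ lies between the restricted product of the $O_w$ and that of their normalizers. Hence $\Lambda$ is $S'$-arithmetic, with $S'=\{v\}\cup\{w:O_w=G_w\}$.
\end{proof}

\end{document}
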